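# A state-independent linear light cone for lattice φ⁴ and P(φ) models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lieb–Robinson bound with a strictly linear light cone for harmonically coupled oscillators in any confining polynomial potential of degree at least four. This includes lattice φ⁴ theory in every dimension and at every coupling. The bound holds in operator norm, so the velocity does not depend on the state or its energy. We deduce a linear light cone for arbitrary bounded observables in states of finite local energy, and norm convergence of the dynamics in infinite volume. For classical lattices we remove the logarithm from the bound of Buttà, Caglioti, Di Ruzza and Marchioro.

## 1. Introduction

Let $(\Lambda,d)$ be a finite metric space. Let $U$ be a real polynomial of degree $2N\ge4$ with leading coefficient $\lambda>0$, and let $J$ be a real symmetric matrix. Put

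$$H=\sum_{x\in\Lambda}\Big(\frac{p_x^2}{2}+U(q_x)\Big)-\frac12\sum_{x,y}J_{xy}q_xq_y,\qquad \|J\|=\max_x\sum_y|J_{xy}|e^{d(x,y)}.$$

Diagonal entries of $J$ are allowed, so this includes the lattice φ⁴ model on subsets of $\mathbb Z^D$ with a mass term of either sign. The quantum dynamics on $L^2(\mathbb R^\Lambda)$ is $\tau_t(A)=e^{itH}Ae^{-itH}$.

The problem is whether influence travels at a finite speed, as it does in spin systems [8]. The usual proofs fail because both the coupling and $U''$ are unbounded.

### 1.1 Previous results

**Classical lattices.**

- Marchioro, Pellegrinotti, Pulvirenti and Triolo [9] confined perturbations to distance $t^{4/3}$ in thermal equilibrium.
- For quartic $U$, Buttà, Caglioti, Di Ruzza and Marchioro [3] improved this to $t\log^\alpha t$ for $\alpha>1/2$, almost surely under invariant superstable measures.
- Buttà and Marchioro [4] extended the logarithmic bound to other polynomial forces. They left open whether it holds with $ct$.

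**Quantum lattices.**

- Nachtergaele, Raz, Schlein and Sims [10] proved a linear cone for a class of bounded perturbations of the harmonic lattice. The infinite-volume dynamics for such perturbations was constructed in [11]. These results exclude $q^4$, as does the truncation method of Tong et al. [13].
- Lemm and Siebert [7] recently treated φ⁴ in states with bounded $s$-th moments of the on-site energy, for even $s>D+1$. Their error decays polynomially in the distance $R$, and their cone is $R\gtrsim|t|^{3s/(s-D-1)}$. They ask what the optimal cone is. They also obtain the thermodynamic limit of expectation values.
- The preprint [14], which I know only from excerpts, announces polynomial and almost-linear cones for φ⁴.

### 1.2 New results

Let $w(q,p)=(1+p^2+q^{2N})^{1/2N}$. Let $S^m$ be the space of smooth functions on $\mathbb R^2$ for which all the seminorms

$$|a|_{m,k}=\sum_{\mu+\nu\le k}\frac1{\mu!\,\nu!}\sup w^{\mu+N\nu-m}\,|\partial_q^\mu\partial_p^\nu a|$$

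are finite. Write $|a|_k=|a|_{0,k}$. These norms on $S^0$ are submultiplicative.

We write $\hat a=\operatorname{Op}(a)$ for the Weyl quantization, and a subscript $x$ places a symbol or operator at site $x$. The operators $\hat a$ with $a\in S^0$ are bounded. They include every finite matrix in the harmonic oscillator basis. Let $K$ be the operator $1+p^2+q^{2N}$.

In the theorems below $\|J\|\le J_0$. The constants $C,v$ depend only on $U$ and $J_0$, while $k$ and $\theta>0$ depend only on $N$.

**Theorem 1 (operator-norm light cone).** Let $\emptyset\ne Y\subset\Lambda$, $x\in\Lambda$, $a\in S^0$ and $t\in\mathbb R$.

(a) For every bounded $B$ supported in $Y$,
$$\|[\tau_t(\hat a_x),B]\|\le C|a|_k\|B\|\,e^{v|t|-d(x,Y)}.$$

(b) Let $\tau'$ be the dynamics for a symmetric $J'$ with $\|J'\|\le J_0$ whose rows outside $Y$ agree with those of $J$. Then
$$\|\tau_t(\hat a_x)-\tau'_t(\hat a_x)\|\le C|a|_k\,e^{v|t|-d(x,Y)}.$$

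For $U=\lambda q^4$ one can take $v=c(J_0^{1/2}+\lambda^{1/3})$ with an absolute constant $c$.

**Theorem 2 (arbitrary observables).** Let $B$ be bounded and supported in $Y$, let $X\subset\Lambda$ and $t\in\mathbb R$. There is $B'$ supported in $\Lambda\setminus X$, with $\|B'\|\le\|B\|$, such that for every density matrix $\rho$,
$$\|(\tau_t(B)-B')\rho^{1/2}\|_{2}\le C\|B\|\sum_{x\in X}(\operatorname{Tr}\rho K_x)^{1/2}e^{\theta(v|t|-d(x,Y))}.$$
Here $\|\cdot\|_2$ is the Hilbert–Schmidt norm. For every bounded $A$ supported in $X$, $|\operatorname{Tr}\rho[\tau_t(B),A]|$ is at most $2\|A\|$ times the right side.

Compared with [7], the cone is linear, the tail is exponential, and only the first energy moment is needed.

**Theorem 3 (infinite volume).** Let $J$ be a bounded, symmetric, finite-range matrix on $\mathbb Z^D$. Let $\tau^\Lambda$ be the dynamics on the quasi-local algebra obtained by setting $J_{xy}=0$ unless $x,y\in\Lambda$. There is a $C^*$-subalgebra $\mathfrak A$, containing every $\hat a_x$ with $a\in S^0$, such that $\tau^\Lambda_t(A)$ converges in norm for all $A\in\mathfrak A$ as $\Lambda\uparrow\mathbb Z^D$. The limits form a one-parameter group of automorphisms of $\mathfrak A$.

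**Theorem 4 (classical lattices).** Write $z_x=(q_x,p_x)$, and let $\Phi_t$ be the classical flow. For every initial condition $z$,
$$\Big\|\frac{\partial \Phi_t(z)_x}{\partial z_y}\Big\|\le C\,w(z_x)^Nw(z_y)^{N-2}e^{v|t|-d(x,y)}.$$
Consequently, for the infinite quartic crystal of [3] and each $b>0$, there is $c<\infty$ such that
$$\lim_{t\to\infty}\ \sup_{x:\,|x-y|>ct}e^{bt}\,|\{f_y,g_x\circ\Phi_t\}(z)|=0.$$
This holds for all one-site functions $f,g$ with bounded derivatives and for every $z$ in the phase space of [3].

The theorems concern scalar oscillators with harmonic coupling. I make no claim about anharmonic couplings.

### 1.3 The idea

The strategy resembles that of Baccelli, Błaszczyszyn and Mirsadeghi [1]. They bound the speed of information in a wireless network where received powers are unbounded, and they do so by looking at the receiver. Strong transmitters jam one another, so each vertex of their space-time graph has in-degree at most a constant $\xi$, in every configuration. Hence at most $\xi^n$ paths of $n$ steps end at a vertex, and an exponential penalty on distance beats this count.

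We also look at the receiver, though no lemma of [1] applies directly. In an anharmonic lattice a strong transmitter jams itself. An oscillator of amplitude $A$ has frequency of order $A^{N-1}$, so its oscillation delivers an impulse of order only $A^{2-N}\le1$.

Proposition 6 shows that this cancellation survives in the interacting system, in every state. Proposition 8 is then the analogue of the in-degree bound: the distance-weighted influence entering a site in one time step is at most $\xi$. Iteration gives $\xi^n$.

The cancellation is implemented by shifting the receiver's momentum. Hairer and Mattingly [5] used such a shift next to one very energetic oscillator in a short chain. Here it is done self-consistently, at all sites and all energy scales.

## 2. One oscillator

### 2.1 Normalization

Substitute $q=sq'$ and $p=\sqrt{2\lambda}\,s^Np'$, and put
$$\Gamma=\sqrt{2\lambda}\,s^{N-1},\qquad \hbar=(\sqrt{2\lambda}\,s^{N+1})^{-1}.$$
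Then $[q',p']=i\hbar$ and $tH=\Gamma tH'/\hbar$. The Hamiltonian $H'$ has potential $U(s\,\cdot)/(2\lambda s^{2N})$ and coupling $J/\Gamma^2$. The substitution changes the seminorms only by constant factors.

Taking $s$ large and dropping primes, we may assume
$$U(q)=\tfrac12q^{2N}+\sum_{i<2N}c_iq^i,\qquad |c_i|\le\varepsilon,\quad \|J\|\le\varepsilon,\quad 0<\hbar\le\varepsilon, \tag{1}$$
with $\tau_t(A)=e^{itH/\hbar}Ae^{-itH/\hbar}$.

The number $\varepsilon=\varepsilon(N)$ will be small. **In Sections 2–6, constants depend only on $N$ and on the seminorms involved. They do not depend on $\varepsilon$, $\hbar$ or $\Lambda$.**

### 2.2 Standard facts

We use the Weyl calculus for the metric $dq^2/w^2+dp^2/w^{2N}$ [6, Theorems 18.5.4 and 18.6.3]. The following hold uniformly in $\hbar\in(0,1]$.

- **(W1)** There is $k_0$ such that $\|\hat a\|\le C|a|_{k_0}$ for $a\in S^0$.
- **(W2)** We have $\hat a\hat b=\operatorname{Op}(a\#b)$. The map $(a,b)\mapsto a\#b$ is continuous from $S^m\times S^{m'}$ to $S^{m+m'}$. The map $(a,b)\mapsto\hbar^{-1}(a\#b-ab)$ is continuous into $S^{m+m'-N-1}$.

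We also use global elliptic regularity, for fixed $\Lambda$ and $\hbar$ (see [12]). The operator $H$ is essentially self-adjoint on the Schwartz space $\mathcal S$, its unitary group acts smoothly on $\mathcal S$, and each $K_x$ is $H$-bounded. The norms $\|K^n\phi\|$ define the topology of $\mathcal S(\mathbb R)$. Commutators with unbounded operators are understood as forms on $\mathcal S$.

Let $\Theta_j(q,p)=(2^{-j}q,2^{-Nj}p)$ for $j\ge0$. Since $2^jw\circ\Theta_j\ge w$,
$$|b\circ\Theta_j|_l\le|b|_l. \tag{2}$$
A unitary dilation carries $\operatorname{Op}(b\circ\Theta_j)$ to the quantization of $b$ with Planck constant $\hbar_j=2^{-(N+1)j}\hbar$.

### 2.3 Energy shells and angles

Put $h=p^2+2U(q)$ and $L=p\partial_q-U'(q)\partial_p$. Fix a smooth nonincreasing $\psi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\psi_j=\psi(2^{-2Nj}h)$ for $j\ge0$, and $\psi_j=0$ for $j<0$. For $j\ge0$ define
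$$\varphi_j=\psi_j-\psi_{j-1},\qquad \chi_j=\psi_{j+1}-\psi_{j-2}.$$

These functions are annihilated by $L$, and $\sum_j\varphi_j=1$. We have $\chi_j=1$ near $\operatorname{supp}\varphi_j$, and $w\asymp2^j$ on $\operatorname{supp}\chi_j$. The $\psi_j$ and all sums $\sum_{j\le j_0}\pm\chi_j$ lie in a bounded subset of $S^0$. Also
$$|\varphi_ja|_{m',l}\le C2^{(m-m')j}|a|_{m,l}. \tag{3}$$

**Lemma 1.** There is $\omega\ge0$, with bounded seminorms in $S^{N-1}$, such that $L\omega=0$, $1+\omega\asymp w^{N-1}$, and the following hold.

(a) Each $u\in S^0$ can be written as $\sum_{n\in\mathbb Z}u_n$, with $Lu_n=in\omega u_n$ for $n\ne0$. For every $l$, the quantity $|Lu_0|_l+\sum_n(1+|n|)|u_n|_l$ is bounded by a seminorm of $u$.

(b) For $j\ge0$ there are real $G_j,b_j\in S^0$ such that, for every $l$,
$$LG_j=q-b_j,\qquad |G_j|_l\le C2^{-(N-2)j},\qquad |b_j|_l\le C2^j.$$

*Proof.* The map $\Theta_j$ turns $L$ into $2^{(N-1)j}$ times the vector field of the potential $2^{-2Nj}U(2^j\,\cdot)$. The lower coefficients of this potential are $O(\varepsilon2^{-j})$.

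For the potential $q^{2N}/2$, the annulus $\{1/4\le h\le2^{2N}\}$ is foliated by periodic orbits. By the implicit function theorem this persists for small lower coefficients, and the period is smooth in the point and the coefficients.

On $\{h\ge1/4\}$ let $\omega_0=2\pi/\text{period}$, and let $\varrho_\vartheta$ be the $2\pi$-periodic flow of $\omega_0^{-1}L$. Set
$$a^{[n]}=\frac1{2\pi}\int_0^{2\pi}e^{-in\vartheta}\,a\circ\varrho_\vartheta\,d\vartheta,\qquad\text{so that}\quad La^{[n]}=in\omega_0a^{[n]}.$$

On this region, $S^m$ estimates for $a$ amount to bounds, uniform in $j$, on the derivatives of $2^{-mj}a\circ\Theta_j^{-1}$ on the annuli. By compactness, $\omega_0^{\pm1}$ therefore satisfy $S^{\pm(N-1)}$ estimates. Likewise, if $a\in S^m$, then $a^{[n]}$ satisfies $S^m$ estimates. Integration by parts in $\vartheta$ shows that their constants decay faster than any power of $n$.

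The orbit average of $q$ vanishes when the lower coefficients vanish. Hence $2^{-j}q^{[0]}\circ\Theta_j^{-1}$ is $O(2^{-j})$ with all its derivatives. That is, $q^{[0]}$ satisfies $S^0$ estimates.

Take $\omega=(1-\psi(2h))\omega_0$, which equals $\omega_0$ where $h\ge1$. For (a), take
$$u_n=(1-\psi_0)u^{[n]}\quad(n\neq0),\qquad u_0=\psi_0u+(1-\psi_0)u^{[0]}.$$
Then $Lu_0=\psi_0Lu$. For (b), take
$$G_j=(1-\psi_j)\sum_{n\ne0}\frac{q^{[n]}}{in\omega_0},\qquad b_j=\psi_jq+(1-\psi_j)q^{[0]}.$$
The sum defining $G_j$ has order $2-N$, and $w\ge c2^j$ on the support of $1-\psi_j$. Also $w\le C2^j$ on the support of $\psi_j$. This gives the bounds. ∎

## 3. A chain rule for commutators

The equations of motion lose derivatives of symbols. Lemma 3 recovers them. In this section, one-site operators act on $L^2(\mathbb R)$ tensored with any Hilbert space, and $B$ is any bounded operator on that space.

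**Lemma 2.** (a) If $c\in S^0$ is supported in $\operatorname{supp}\varphi_j$, then
$$c=\chi_j\#c\#\chi_j+2^{-j}e\circ\Theta_j,$$
where each Schwartz seminorm of $e$ is bounded by a seminorm of $c$, uniformly in $j$.

(b) For bounded operators $Z_j$, the finite sum $Z=\sum_{j\le j_0}\hat\chi_jZ_j\hat\chi_j$ satisfies $\|Z\|\le C\sup_j\|Z_j\|$ and
$$\|[Z,B]\|\le C\sup_j\|[Z_j,B]\|+C\sup_j\|Z_j\|\ \sup_\pm\Big\|\Big[\sum_{j\le j_0}\pm\hat\chi_j,B\Big]\Big\|.$$

*Proof.* (a) After composition with $\Theta_j^{-1}$, both $c$ and $\chi_j$ are supported in a fixed compact set, with controlled derivatives. Apply (W2) with Planck constant $\hbar_j\le2^{-j}$, and use $\chi_jc\chi_j=c$.

(b) For any bounded operators $P_j,Q_j$,
$$\Big\|\sum P_jZ_jQ_j\Big\|\le\Big\|\sum P_jP_j^*\Big\|^{1/2}\sup_j\|Z_j\|\,\Big\|\sum Q_j^*Q_j\Big\|^{1/2}.$$
Averaging over independent signs gives $\|\sum P_jP_j^*\|^{1/2}\le\sup_\pm\|\sum\pm P_j\|$, and similarly for $Q_j$. Apply this to $Z$ and to the three sums that the Leibniz rule gives for $[Z,B]$. Finally, $\|\sum\pm\hat\chi_j\|\le C$ by (W1). ∎

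**Lemma 3.** There are $k\ge k_0$ and a family $\mathcal U\subset S^0$, with $\sup_{u\in\mathcal U}|u|_l\le C_l$ for **every** $l$, such that
$$\|[\hat a,B]\|\le C|a|_k\sup_{u\in\mathcal U}\|[\hat u,B]\|\qquad(a\in S^0).$$

*Proof.* **Step 1: Schwartz symbols.** Let $w_0=w^{-2N}$. By (W2), $K\hat w_0=1+\hat w_1$ with $w_1=O(\hbar)$ in $S^0$. For small $\varepsilon$ we have $\|\hat w_1\|\le1/2$. Thus $E=K^{-1}$ satisfies
$$\hat cE=\operatorname{Op}(c\#w_0)(1+\hat w_1)^{-1}\qquad(c\in S^{2N}). \tag{4}$$
In particular, $\|\hat cE\|$ is bounded by an $S^{2N}$ seminorm of $c$.

Let $\eta$ be the maximum of $\|[\hat u,B]\|$ over the four symbols
$$w_0,\quad w_1,\quad q\#w_0,\quad p\#w_0. \tag{5}$$
By (4), the commutators of $B$ with $E$, $qE$ and $pE$ have norm at most $C\eta$. The identity
$$E[q,B]E=E[qE,B]-Eq[E,B]$$
then gives $\|E[q,B]E\|\le C\eta$. The same holds for $p$.

Let $\ell=\zeta_1q+\zeta_2p$ and $W_s=e^{is\ell}$. The symbol of $W_s^*KW_s$ is a translate of $w^{2N}$. So (4) gives $\|KW_sE\|\le C\langle\zeta\rangle^{2N}$ for $|s|\le1$, and the same bound holds for the adjoint. Now
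$$E[W_1,B]E=i\int_0^1(EW_sK)\,(E[\ell,B]E)\,(KW_{1-s}E)\,ds.$$
It follows that $\|[EW_1E,B]\|\le C\langle\zeta\rangle^{4N+1}\eta$.

For a Schwartz symbol $b$, write $\hat b=E\hat cE$ with $c=w^{2N}\#b\#w^{2N}$. By Fourier inversion, $\hat c$ is an integral of the operators $W_1$ against the Fourier transform of $c$. Hence
$$\|[\hat b,B]\|\le C\|b\|_*\,\eta \tag{6}$$
for a fixed Schwartz seminorm $\|\cdot\|_*$.

**Step 2: all scales.** Let $\mathcal U$ consist of all sums $\sum_{j\le j_0}\pm\chi_j$ and all symbols $u\circ\Theta_j$, where $u$ is one of the symbols (5) formed with Planck constant $\hbar_j$. This family is bounded in $S^0$ by (2).

Now let $\eta=\sup_{u\in\mathcal U}\|[\hat u,B]\|$. By dilation, (6) holds with $\operatorname{Op}(b\circ\Theta_j)$ on the left, for every $j$.

Take $k$ large. Then $Z_j=\operatorname{Op}(\varphi_ja)$ satisfies $\|Z_j\|\le C|a|_k$ and $\|[Z_j,B]\|\le C|a|_k\eta$. By Lemma 2(a) and (6),
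$$\|[Z_j-\hat\chi_jZ_j\hat\chi_j,B]\|\le C2^{-j}|a|_k\eta.$$
Lemma 2(b) now gives $\|[\sum_{j\le j_0}Z_j,B]\|\le C|a|_k\eta$. These partial sums converge weakly to $\hat a$. ∎

Fix this $k$. Fix also $C_0\ge1$ with $\|\hat a\|\le C_0|a|_k$.

## 4. Many-body symbols

We treat both parts of Theorem 1 together. Let $J^0,J^1$ satisfy (1) and have equal rows outside $Y$. Introduce a variable $\sigma\in\{0,1\}$, write $J=J^\sigma$, and let $H=H^0\oplus H^1$ act on $L^2(\mathbb R^\Lambda)\otimes\mathbb C^2$.

Regard $\sigma$ as the variable at an extra site $*$. Symbols at $*$ are functions of $\sigma$. They are quantized as diagonal matrices, and each of their seminorms is defined to be the maximum norm.

Put $\delta(x)=d(x,Y)$ and $\delta(*)=0$. For bounded $B$ define
$$\alpha_y(B)=\sup_{|a|_k\le1}\|[\hat a_y,B]\|,\qquad \alpha(B)=\max_{y\in\Lambda\cup\{*\}}e^{\delta(y)}\alpha_y(B).$$
Let $[\![Z]\!]_x$ be the least $M$ such that
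$$\|Z\|\le M\qquad\text{and}\qquad\|[Z,B]\|\le Me^{-\delta(x)}\alpha(B)\ \text{ for all bounded }B.$$
Bounds on $[\![Z]\!]_x$ pass to weak limits. Write $\Omega_x=\hat\omega_x$.

Let $\mathcal D=(i/\hbar)[H,\cdot\,]$. Since $H$ is a polynomial, the Moyal expansion terminates. For every tempered symbol $F$,
$$\mathcal D\hat F=\operatorname{Op}(VF+\mathcal MF), \tag{7}$$
where
$$V=\sum_y(L_y+f_y\partial_{p_y}),\qquad f_x=\sum_yJ_{xy}q_y,$$
$$\mathcal M=\sum_y\mathcal M_y,\qquad \mathcal M_y=-\sum_{n=1}^{N-1}\frac{(-\hbar^2/4)^n}{(2n+1)!}\,U^{(2n+1)}(q_y)\,\partial_{p_y}^{2n+1}.$$
Here $V$ is the classical vector field and $f_x$ is the force received at $x$. The operator $\mathcal M_y$ lowers the order of a one-site symbol by $N+3$.

Fix $l\ge k+2N$ so large that the following one-site maps are bounded from $|\cdot|_l$ to $|\cdot|_k$:

- $a\mapsto\mathcal M_ya$;
- $a\mapsto\omega\#(w^{1-N}a)$;
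- the map $c\mapsto e\circ\Theta_j$ of Lemma 2(a).

Let $\mathfrak F$ consist of the functions
$$F=\sum_i\lambda_i\prod_{y\in X_i}(a^{i,y})_y,\qquad X_i\subset\Lambda\cup\{*\},\quad a^{i,y}\in S^0,\quad\lambda_i\in\mathbb C,$$
for which
$$\|F\|_x=\inf\sum_i|\lambda_i|\,\kappa^{|X_i|}\,\pi_x(X_i)\prod_{y\in X_i}|a^{i,y}|_l<\infty.$$
The infimum is over all such representations, and
$$\kappa=4C_0,\qquad \pi_x(X)=\max_{y\in X\cup\{x\}}e^{\delta(x)-\delta(y)}.$$

Each norm $\|\cdot\|_x$ makes $\mathfrak F$ a Banach algebra under pointwise multiplication. Indeed, all the weights are submultiplicative, and representations of the terms of an absolutely convergent series can be concatenated. The norm dominates the supremum norm, and the series can be differentiated termwise $l$ times.

**Lemma 4.**

(a) $[\![\hat F]\!]_x+[\![\operatorname{Op}(\mathcal MF)]\!]_x+[\![\Omega_x\operatorname{Op}(w_x^{1-N}F)]\!]_x\le C\|F\|_x$.

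(b) If each $c^j\in S^0$ is supported in $\operatorname{supp}\varphi_j$, then
$$\Big[\!\!\Big[\operatorname{Op}\sum_jc^j_xF_j\Big]\!\!\Big]_x\le C\sup_j|c^j|_l\|F_j\|_x.$$

(c) $\|\sum_yJ_{xy}F_y\|_x\le2\kappa\varepsilon\max_y\|F_y\|_y$.

*Proof.* (a) The quantization of $P=\prod_{y\in X}(a^y)_y$ is a tensor product. The Leibniz rule and $|X|\le2^{|X|}$ give
$$[\![\hat P]\!]_x\le(2C_0)^{|X|}\pi_x(X)\prod_y|a^y|_k.$$
The symbol $\mathcal MP$ is a sum of at most $2^{|X|}$ products, each with one factor changed. The third operation changes only the factor at $x$, which we take to be $1$ if it is absent. Use the choice of $l$ and sum over a representation of $F$.

(b) Let $Z_j=\operatorname{Op}(c^j_xF_j)$, and let $M$ be the supremum on the right. By (a), $[\![Z_j]\!]_x\le CM$. Applying Lemma 2(a) to the factor at $x$ in each product gives
$$[\![Z_j-\hat\chi_{j,x}Z_j\hat\chi_{j,x}]\!]_x\le C2^{-j}M.$$
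Now use Lemma 2(b), together with $\|[\sum\pm\hat\chi_{j,x},B]\|\le C\alpha_x(B)$, and pass to the weak limit.

(c) We have $\|F\|_x\le e^{d(x,y)}\|F\|_y$, because $\delta$ is $1$-Lipschitz. If $x\notin Y$, then $J_{xy}$ is a constant. If $x\in Y$, it is a symbol at $*$, and $\|J_{xy}\|_x\le\kappa(|J^0_{xy}|+|J^1_{xy}|)$. Sum over $y$. ∎

## 5. The input to a site is bounded

We need to substitute many-body symbols into one-site symbols. For this we first make the latter entire in $p$. With $\gamma$ the standard Gaussian density, put
$$a^\flat(q,p)=\int a(q,p-\varepsilon s)\gamma(s)\,ds.$$
Then $q^\flat=q$, and integration by parts gives
$$L(a^\flat)=(La-\varepsilon^2\partial_q\partial_pa)^\flat. \tag{8}$$

**Lemma 5.** Let $a\in S^m$, and let $g,g'\in\mathfrak F$ be real with $\|g\|_x,\|g'\|_x\le R\varepsilon$. Then
$$\big\|w_x^{N-m}\big(a^\flat(q_x,p_x-g)-a_x\big)\big\|_x\le C_R\,\varepsilon\,|a|_{m,l+1},$$
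$$\big\|w_x^{N-m}\big(a^\flat(q_x,p_x-g)-a^\flat(q_x,p_x-g')\big)\big\|_x\le C_R\,|a|_{m,l+1}\|g-g'\|_x.$$

*Proof.* Translation by $\varepsilon s$ in $p$ multiplies a seminorm by at most $C\langle s\rangle^C$. Since $\partial_pa\in S^{m-N}$, this gives
$$|a^\flat-a|_{m-N,l}\le C\varepsilon|a|_{m,l+1}.$$
For $n\ge1$,
$$\partial_p^na^\flat=\varepsilon^{1-n}\int(\partial_pa)(q,p-\varepsilon s)\,\gamma^{(n-1)}(s)\,ds.$$
The Hermite polynomial $\gamma^{(n)}/\gamma$ has norm $\sqrt{n!}$ in $L^2(\gamma)$. By Cauchy–Schwarz,
$$|\partial_p^na^\flat|_{m-N,l}\le C\varepsilon^{1-n}\sqrt{(n-1)!}\;|a|_{m,l+1}.$$
Insert these bounds into the Taylor series
$$a^\flat(q_x,p_x-g)=\sum_n\frac{(-g)^n}{n!}(\partial_p^na^\flat)_x.$$
Use $\|g^n\|_x\le(R\varepsilon)^n$ and $\|g^n-g'^n\|_x\le n(R\varepsilon)^{n-1}\|g-g'\|_x$. The resulting series converge because $\sum R^n/\sqrt{n!}<\infty$. ∎

The next proposition splits the force at $x$ into the time derivative of a small quantity and a remainder. There is one splitting for each energy scale $j$ of the receiver. The bounds are independent of the energies at all other sites.

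**Proposition 6.** For small $\varepsilon$ there are real $g^j_x,r^j_x\in\mathfrak F$ with
$$f_x=Vg^j_x+r^j_x,\qquad \|g^j_x\|_x\le C\varepsilon2^{-(N-2)j},\qquad\|r^j_x\|_x\le C\varepsilon2^j.$$

*Proof.* Let $R=2\kappa(\kappa\sup_j|G_j|_l+1)$. For fixed $j$, consider the system
$$g_x=\sum_yJ_{xy}\,G_j^\flat(q_y,p_y-g_y),\qquad x\in\Lambda. \tag{9}$$
Apply Lemma 4(c) and Lemma 5 with $m=N$. For small $\varepsilon$, the right side of (9) preserves the set of real families with $\max_x\|g_x\|_x\le R\varepsilon$. On that set it is Lipschitz with constant $C\varepsilon<1$. Let $g^j$ be its fixed point.

Define
$$T^j_xa=a^\flat(q_x,p_x-g^j_x).$$
Lemma 5 gives $\|T^j_xa\|_x\le C|a|_{l+1}$ for $a\in S^0$. The bound on $g^j_x$ now follows from (9) and Lemma 1(b).

Define the function $r^j_x=f_x-Vg^j_x$. Then
$$Vq_x=(p_x-g^j_x)+g^j_x,\qquad V(p_x-g^j_x)=-U'(q_x)+r^j_x.$$
The chain rule and (8) give
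$$VT^j_xa=T^j_x(La-\varepsilon^2\partial_q\partial_pa)+g^j_x\,T^j_x\partial_qa+r^j_x\,T^j_x\partial_pa. \tag{10}$$

Apply $V$ to (9) and use $T^j_yLG_j=q_y-T^j_yb_j$. The unbounded terms $J_{xy}q_y$ cancel exactly, leaving
$$r^j_x=\sum_yJ_{xy}\Big(T^j_y(b_j+\varepsilon^2\partial_q\partial_pG_j)-g^j_y\,T^j_y\partial_qG_j-r^j_y\,T^j_y\partial_pG_j\Big).$$

This is a linear system for $r^j$. By Lemma 4(c), its inhomogeneous term has norm at most $C\varepsilon2^j$, and its linear part has norm at most $C\varepsilon\le1/2$. It therefore has a solution in $\mathfrak F^\Lambda$ with the stated bound. At each point of phase space the system is also a contraction on $\mathbb C^\Lambda$, so this solution equals $r^j$. ∎

Taking $j=0$ and using (7) gives, for instance,
$$\Big\|\int_0^t\tau_s(\hat f_x)\,ds\Big\|\le C\varepsilon(1+|t|).$$
So the impulse received by a site is a bounded operator, although the force is not.

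We now dress each observable, using on each shell the corresponding shift. Fix $x$. For $a\in S^{N-1}$ put
$$\Delta a=\sum_j\big(T^j_x(\varphi_ja)-(\varphi_ja)_x\big),\qquad \tilde a=\operatorname{Op}(a_x+\Delta a).$$
By (3) and Lemma 5, with $m=N$ and $m=1$ respectively,
$$\|\Delta a\|_x\le C\varepsilon|a|_{N-1,l+1},\qquad \|w_x^{N-1}\Delta a\|_x\le C\varepsilon|a|_{l+1}. \tag{11}$$
The second bound is for $a\in S^0$.

**Lemma 7.** There is $l'$ such that the following hold.

(a) $[\![\tilde\omega-\Omega_x]\!]_x\le C\varepsilon$ and $[\![\mathcal D\tilde\omega]\!]_x\le C$.

(b) If $a,a'\in S^0$, $n\in\mathbb Z$ and $La=in\omega a+a'$, then
$$[\![\tilde a-\hat a_x]\!]_x\le C\varepsilon|a|_{l'},\qquad [\![\mathcal D\tilde a-in\Omega_x\tilde a]\!]_x\le C\big((1+|n|)|a|_{l'}+|a'|_{l'}\big).$$

*Proof.* The first bound in each part follows from (11) and Lemma 4(a). We claim that, whenever $a$ and $La$ lie in $S^{N-1}$,
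$$[\![\mathcal D\tilde a-\widetilde{La}]\!]_x\le C|a|_{N-1,l+3}. \tag{12}$$

Normalize $|a|_{N-1,l+3}=1$ and put $a^j=\varphi_ja$, so that $La^j=\varphi_jLa$. Sum (10) over $j$, in the sense of tempered distributions, and use (7). The operator in (12) has symbol
$$\mathcal Ma_x+\mathcal M\Delta a+\sum_j\Big(-\varepsilon^2T^j_x\partial_q\partial_pa^j+g^j_xT^j_x\partial_qa^j+r^j_xT^j_x\partial_pa^j\Big).$$

The first term is a one-site symbol with $|\cdot|_k\le C$. The second is controlled by (11) and Lemma 4(a). For the sum, (3) gives
$$|\partial_q\partial_pa^j|_{l+1}\le C2^{-2j},\qquad|\partial_qa^j|_{l+1}\le C2^{(N-2)j},\qquad|\partial_pa^j|_{l+1}\le C2^{-j}.$$
So the terms containing $\varepsilon^2$ are summable in $\mathfrak F$. By Proposition 6,
$$\|g^j_x\|_x|\partial_qa^j|_{l+1}+\|r^j_x\|_x|\partial_pa^j|_{l+1}\le C\varepsilon. \tag{13}$$

For $c$ supported in $\operatorname{supp}\varphi_j$, Lemma 5 with $m=N$ gives $\|T^j_xc-c_x\|_x\le C2^{-Nj}|c|_{l+1}$. Hence removing $T^j_x$ from the last two terms produces errors that are summable in $\mathfrak F$. What remains is
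$$\sum_j\big(g^j_x(\partial_qa^j)_x+r^j_x(\partial_pa^j)_x\big),$$
which is controlled by (13) and Lemma 4(b). This proves (12).

Part (a) follows because $L\omega=0$. For (b), we have $\widetilde{La}=in\,\widetilde{\omega a}+\widetilde{a'}$ and
$$\widetilde{\omega a}-\Omega_x\tilde a=\operatorname{Op}(\Delta(\omega a))+\operatorname{Op}(\omega a-\omega\#a)_x-\Omega_x\operatorname{Op}(\Delta a).$$
Each term on the right has $[\![\cdot]\!]_x\le C|a|_{l'}$ for $l'$ large. This follows from (11) and Lemma 4(a) for the outer terms, and from (W2) for the middle one. ∎

## 6. One time step

Let $\beta_x(B)\in[0,\infty]$ be the norm of the form $[\Omega_x,B]$. Define
$$\mathcal N(B)=\|B\|+\max_{x\in\Lambda\setminus Y}e^{\delta(x)}\big(\alpha_x(B)+\beta_x(B)\big),$$
where an empty maximum is $0$. This quantity does not depend on $J$. Since $\alpha_y(B)\le2C_0\|B\|$ at every site, we have $\alpha(B)\le C\mathcal N(B)$.

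**Proposition 8.** For small $\varepsilon$ there is $\xi=\xi(N)\ge1$ such that
$$\mathcal N(\tau_t(B))\le\xi\,\mathcal N(B)\qquad\text{for }|t|\le1.$$

*Proof.* Assume $\mathcal N(B)<\infty$. Put $B_t=\tau_{-t}(B)$ with $0\le t\le1$; the other sign is identical. The function $\alpha(B_t)$ is bounded because $\Lambda$ is finite. All norms below are lower semicontinuous in $t$, hence measurable.

**Frequencies.** Let $Q=\tilde\omega-\Omega_x$. On $\mathcal S$,
$$\tau_t(\Omega_x)=\Omega_x+Q-\tau_t(Q)+\int_0^t\tau_s(\mathcal D\tilde\omega)\,ds.$$
Take the commutator with $B$. Lemma 7(a) gives
$$e^{\delta(x)}\beta_x(B_t)\le e^{\delta(x)}\beta_x(B)+C\alpha(B)+C\alpha(B_t)+C\int_0^t\alpha(B_s)\,ds. \tag{14}$$
In particular, $\beta_x(B_t)$ is bounded on $[0,1]$ for $x\notin Y$.

**Phases.** Let $x\notin Y$. Take $a,n$ as in Lemma 7(b), and put $Z=\mathcal D\tilde a-in\Omega_x\tilde a$. We claim that
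$$\|[\tilde a,B_t]\|\le\|[\tilde a,B]\|+\int_0^t\Big(\|[Z,B_s]\|+|n|\,\|\tilde a\|\,\beta_x(B_s)\Big)ds. \tag{15}$$
The point, as in the usual Lieb–Robinson argument [10], is that the large term generates a unitary motion.

By (4), $\|\Omega_x\phi\|^2\le C\|\phi\|\,\|K_x\phi\|$. So $\Omega_x$ is infinitesimally $H$-bounded. By the Kato–Rellich theorem, $H_n=H-\hbar n\Omega_x$ is self-adjoint on $D(H)$, with core $\mathcal S$. As forms on $D(H)$,
$$Z=\frac i\hbar(H_n\tilde a-\tilde aH).$$

Put
$$P_t=e^{-itH/\hbar},\quad R_t=e^{-itH_n/\hbar},\quad A_t=R_t^*\tilde aP_t,\quad C_t=R_t^*B_tR_t.$$
Then
$$\dot A_t=R_t^*ZP_t,\qquad \dot C_t=-inR_t^*[\Omega_x,B_t]R_t.$$
These identities hold first as forms on $D(H)$. Their right sides are uniformly bounded, so the first holds strongly and the second weakly on the whole space.

Since $R_t^*[\tilde a,B_t]P_t=A_tB-C_tA_t$, its weak derivative is
$$R_t^*\big([Z,B_t]+in[\Omega_x,B_t]\tilde a\big)P_t.$$
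Integrating proves (15).

**Closing the estimate.** Let $u\in\mathcal U$, and expand $u=\sum_nu_n$ by Lemma 1(a). Apply (15) and Lemma 7(b) to each $u_n$, with $a'=0$ for $n\ne0$ and $a'=Lu_0$ for $n=0$.

The sums over $n$ are bounded uniformly in $u$, because $\mathcal U$ is bounded in every seminorm. Replacing $\tilde u_n$ by $(\hat u_n)_x$ on the left of (15) costs at most $C\varepsilon e^{-\delta(x)}\alpha(B_t)$ in total. Lemma 3 therefore gives
$$e^{\delta(x)}\alpha_x(B_t)\le C\alpha(B)+C\varepsilon\,\alpha(B_t)+C\int_0^t\big(\alpha(B_s)+e^{\delta(x)}\beta_x(B_s)\big)ds. \tag{16}$$

Insert (14) into (16). At the sites of $Y\cup\{*\}$, use $\alpha_y(B_t)\le2C_0\|B\|$. Taking the maximum over sites gives
$$\alpha(B_t)\le C\mathcal N(B)+C\varepsilon\,\alpha(B_t)+C\int_0^t\alpha(B_s)\,ds.$$
We now fix $\varepsilon$ so that also $C\varepsilon\le1/2$ here. Gronwall's inequality gives $\alpha(B_t)\le C\mathcal N(B)$. Then (14) gives the same bound for $e^{\delta(x)}\beta_x(B_t)$ when $x\notin Y$. ∎

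Iterating gives, for all $t$,
$$\mathcal N(\tau_t(B))\le\xi^{1+|t|}\mathcal N(B). \tag{17}$$

## 7. Proofs of the theorems

### Theorem 1

Both parts are trivial for $x\in Y$, so let $x\notin Y$.

For (a), take $J^0=J^1$. An operator $B$ supported in $Y$ has $\mathcal N(B)=\|B\|$. By (17),
$$\|[\tau_t(\hat a_x),B]\|\le|a|_k\,\alpha_x(\tau_{-t}(B))\le|a|_k\|B\|\,\xi^{1+|t|}e^{-d(x,Y)}.$$

For (b), take $J^0=J$ and $J^1=J'$, and let $B$ exchange the two values of $\sigma$. Then $\mathcal N(B)=1$. The commutator above now has the same norm as the difference of the two evolutions of $\hat a_x$.

Undoing the normalization gives $v=\Gamma\log\xi$. For $U=\lambda q^4$, the conditions (1) hold once $J_0/\Gamma^2\le\varepsilon$ and $2\lambda/\Gamma^3\le\varepsilon$. This gives the stated velocity. ∎

### Theorem 2

We work in the original units. For numbers $E_x>0$ chosen below, let $\Pi_x$ be the spectral projection of $K_x$ on $[0,E_x]$. Let $\mathfrak A_x$ be the finite-dimensional algebra spanned by $1$ and all $\Pi_xA\Pi_x$ with $A$ supported at $x$.

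Since $K\ge p^2+q^2$, the one-site projection $\Pi_x$ has rank at most $E_x$. Each Schwartz seminorm of a normalized eigenfunction of $K$ is polynomially bounded in its eigenvalue. The Weyl symbol of $|\phi\rangle\langle\phi'|$ depends continuously on $\phi,\phi'$ in the Schwartz topologies.

Hence every unitary in $\mathfrak A_x$ is a scalar plus some $\hat a_x$ with $|a|_k\le CE_x^c$, where $c=c(N)$. By Theorem 1(a), its commutator with $\tau_t(B)$ has norm at most
$$\eta_x=CE_x^c\|B\|e^{v|t|-d(x,Y)}.$$

As in [2], average the conjugates of $\tau_t(B)$ over the product of the unitary groups of the $\mathfrak A_x$, $x\in X$. The result $B''$ commutes with these algebras and satisfies
$$\|B''\|\le\|B\|,\qquad\|B''-\tau_t(B)\|\le\sum_{x\in X}\eta_x.$$

Put $\Pi=\prod_{x\in X}\Pi_x$. Since $B''$ commutes with every $\Pi A\Pi$ with $A$ supported in $X$, we have $B''\Pi=B'\Pi$ for some $B'$ supported in $\Lambda\setminus X$ with $\|B'\|\le\|B\|$. If $\Pi=0$, take $B'=0$.

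Let $Z=\tau_t(B)-B'$. Writing $Z=Z\Pi+Z(1-\Pi)$ and using Markov's inequality,
$$\|Z\rho^{1/2}\|_2\le\sum_{x\in X}\Big(\eta_x+2\|B\|E_x^{-1/2}(\operatorname{Tr}\rho K_x)^{1/2}\Big).$$
Choose $\theta=1/(2c+1)$ and $E_x=e^{2\theta(d(x,Y)-v|t|)}$. Since $K_x\ge1$, this proves the first claim.

The same bound holds for $Z^*$. The second claim follows from $[\tau_t(B),A]=[Z,A]$ and Cauchy–Schwarz. ∎

### Theorem 3

Suppose $\Lambda_1,\dots,\Lambda_4$ all contain the ball about $x$ of radius $r$ plus the range of $J$. Work in a larger finite volume, and let $Y$ be the set of its sites at distance greater than $r$ from $x$.

Since $\mathcal N$ does not depend on $J$, we may apply (17) twice to the exchange operator, with different pairs of couplings. This gives
$$\|\tau^{\Lambda_1}_t\tau^{\Lambda_2}_s(\hat a_x)-\tau^{\Lambda_3}_t\tau^{\Lambda_4}_s(\hat a_x)\|\le C|a|_ke^{v(|t|+|s|)-r}.$$
Thus $\tau^\infty_t(\hat a_x)=\lim_\Lambda\tau_t^\Lambda(\hat a_x)$ exists in norm. The joint limit of $\tau_t^{\Lambda_1}\tau_s^{\Lambda_2}(\hat a_x)$ also exists. Taking $\Lambda_1=\Lambda_2$ identifies it as $\tau^\infty_{t+s}(\hat a_x)$. Hence
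$$\tau_t^\Lambda(\tau_s^\infty(\hat a_x))\to\tau^\infty_{t+s}(\hat a_x).$$

Let $\mathfrak A$ be the $C^*$-algebra generated by all the $\tau_s^\infty(\hat a_x)$. The maps $\tau_t^\Lambda$ are isometric $*$-homomorphisms, so convergence extends from the generators to $\mathfrak A$. The limits map $\mathfrak A$ into itself. They satisfy the group law on the generators, and therefore on $\mathfrak A$. ∎

### Theorem 4

Normalize as in (1), but with $\hbar=0$. Replace $\operatorname{Op}$ by the identity, $\#$ by the pointwise product, and $\mathcal D$ by $V$. Take $Y=\{y\}$ and omit the site $*$.

Replace $B$ by a tangent vector $\zeta$ to phase space, and $B_t$ by $\zeta_t=d\Phi_t\,\zeta$. In the definitions of $\alpha_x$, $\beta_x$ and $[\![\cdot]\!]_x$, replace $\|[Z,B]\|$ by $|dZ(\zeta)|$ and $\|Z\|$ by $\sup|Z|$. We check each ingredient.

- Lemma 3 holds with $\mathcal U=\{2^{-j}\chi_jq,\ 2^{-Nj}\chi_jp:j\ge0\}$. Indeed, both $\alpha_x(\zeta)$ and $\sup_{u\in\mathcal U}|du_x(\zeta)|$ are comparable to $w_x^{-1}|dq_x(\zeta)|+w_x^{-N}|dp_x(\zeta)|$.
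- Lemma 4 follows from the Leibniz rule. In part (b), only boundedly many terms are nonzero near any point.
- Lemma 5 and Proposition 6 concern symbols only. Lemma 7 follows from them as before, and so does (14).
- The quantity $F(t)=d\tilde a(\zeta_t)$ satisfies, along the trajectory,
$$\dot F=in\omega_xF+in\,\tilde a\,d\omega_x(\zeta_t)+dZ(\zeta_t).$$
The first term does not change $|F|$, so (15) holds.

Thus (14) and (16) hold at every site, including $y$. The same Gronwall argument shows that
$$M(\zeta)=\max_xe^{d(x,y)}\big(\alpha_x(\zeta)+\beta_x(\zeta)\big)$$
satisfies $M(\zeta_t)\le\xi^{1+|t|}M(\zeta)$.

For a unit vector $\zeta$ at site $y$, we have $M(\zeta)\le Cw(z_y)^{N-2}$. Also
$$|dz_x(\zeta_t)|\le Cw(\Phi_t(z)_x)^N\alpha_x(\zeta_t).$$
By Lemma 7(a), $\omega_x$ changes by at most $C(1+|t|)$ along a trajectory. Hence $w(\Phi_t(z)_x)\le C(1+|t|)w(z_x)$. Increasing $v$ to absorb the power of $1+|t|$ proves the first claim.

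By [3, Theorem 2.1 and Appendix], the infinite quartic flow on their phase space $\mathcal X_0$ is the pointwise limit of the finite-volume flows with free boundary conditions, and it is differentiable in each initial coordinate. The space $\mathcal X_0$ is unchanged by altering one site, and for $z\in\mathcal X_0$ the on-site energies grow at most logarithmically in $|x|$.

Our estimate gives a local Lipschitz bound in $z_y$, uniform in the volume. It therefore passes to the limit. For fixed $y$ and $z$ we obtain
$$|\{f_y,g_x\circ\Phi_t\}(z)|\le C'e^{vt-|x-y|/2},$$
with $C'$ independent of $x$ and $t\ge0$. Any $c>2(v+b)$ gives the second claim. ∎
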